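\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\usepackage[unicode=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\g}{\mathfrak g}
\newcommand{\K}{\mathbb K}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\kk}{\mathfrak k}
\newcommand{\FF}{\mathfrak F}
\newcommand{\hL}{\widehat L}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Kegel's problem in odd characteristic]{Kegel's problem in odd characteristic and solvability of post-Lie algebras}
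\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1963 Kegel asked whether a Lie ring which is the sum of two nilpotent subrings must be solvable. Petravchuk found a counterexample of characteristic $2$. We prove that the prime $2$ is the only obstruction: if a Lie ring $L$ is the sum of two nilpotent subrings, then $2L$ is solvable, with derived length bounded in terms of the two nilpotency classes. In particular, the answer is positive for Lie algebras of arbitrary dimension in every odd characteristic, however small it is compared with the classes. It follows that, outside characteristic $2$, nilpotency of the sub-adjacent bracket of a post-Lie algebra forces its other bracket to be solvable.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A post-Lie algebra carries two Lie brackets, and a good part of its theory describes how one of them constrains the other. This paper deals with the case where one of the two is nilpotent. That case leads to an old question on Lie rings, and we begin by recalling both subjects.

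\emph{Post-Lie} algebras go back to Vallette \cite{Val} and, in numerical analysis, to Munthe-Kaas and Lundervold \cite{MKL}. Such an algebra is a Lie algebra $(\g,[-,-])$ with a bilinear product $\triangleright$ for which every map $x\triangleright-$ is a derivation and
\begin{equation}\label{eq:postlie}
[[x,y]]\triangleright z=x\triangleright(y\triangleright z)-y\triangleright(x\triangleright z),
\quad\text{where}\quad [[x,y]]=x\triangleright y-y\triangleright x+[x,y].
\end{equation}
The bracket $[[-,-]]$ defines the \emph{sub-adjacent} Lie algebra $\overline\g$. Mencattini, Quesney and Silva \cite{MQS} used the post-Lie Magnus expansion to compare the Baker--Campbell--Hausdorff groups of $\g$ and $\overline\g$. One would like to know how far apart these groups can be, and in particular how complicated $\g$ can be when $\overline\g$ is nilpotent. In finite dimension and characteristic zero, $\g$ is then solvable, because it embeds in a sum of two copies of $\overline\g$; see \cite{BDV}, and \cite{DL} for Lie groups. This observation led Burde \cite{Bu} to the problem of bounding the derived length of such a sum. For abstract groups the analogous statement fails: a skew brace with nilpotent multiplicative group and non-solvable additive group was recently constructed in \cite{Sk}.

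\emph{Sums of two nilpotent subrings} were studied by Kegel \cite{Ke}. He proved that an associative ring of this kind is nilpotent, and asked whether a Lie ring of this kind is solvable. For finite-dimensional Lie algebras the answer is known. It is positive in characteristic zero (Goto \cite{Go}, see also Kostrikin \cite{Ko}) and in odd characteristic (Panyukov \cite{Pa}, and Zusmanovich \cite{Z1} for $p>5$). It is negative in characteristic $2$ (Petravchuk \cite{Pe}). These positive results give no bound on the derived length in terms of the classes, and they do not extend formally to infinite dimension. Without finiteness assumptions, we know of published positive answers for only two pairs of classes. A sum of two abelian subalgebras is metabelian, by It\^o's argument \cite{Ito}. Outside characteristic $2$, the sum of an abelian subalgebra and a subalgebra of class $2$ has derived length at most $10$, by a theorem of Petravchuk; see \cite[Section 7]{Bu}. The infinite-dimensional problem is discussed in \cite{Z2}.

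\medskip
\emph{Main results.}
We answer Kegel's question at every prime other than $2$. Theorem \ref{thm:ring} states the following.
\begin{quote}
\emph{For all $c$ and $d$ there is an integer $f(c,d)$ such that, whenever a Lie ring $L$ is the sum of two nilpotent subrings of classes at most $c$ and $d$, the ideal $2L$ is solvable of derived length at most $f(c,d)$.}
\end{quote}

The main case is that of a field of odd characteristic $p$, with classes that may be much larger than $p$. Several familiar tools are missing there. Identities of high degree cannot be polarized, weights cannot be ordered, and simple Lie algebras can have invertible derivations \cite{BKK}. Moreover, tensoring a counterexample with the augmentation ideal of $\K[e_1,e_2,\dots]/(e_1^2,e_2^2,\dots)$ would give a locally nilpotent one, in which no element has a non-zero eigenvalue.

The prime $2$ enters through a short observation. Let $L=A+B$, and let $\zeta$ be a derivation which kills $A$, maps $L$ into an ideal $J$, and is invertible on $J$. Then $J=[B,\zeta]$. Hence each non-zero weight of $B$ on $J$ takes the value $1$ at an element of $B$ where all the other weights vanish. This is incompatible with a non-zero bracket between two such weight spaces, unless $1+1=0$. Most of the proof is needed to reach a situation where this observation applies.

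In Section \ref{sec:fact} we prove an identity which limits the number of weights. In Section \ref{sec:two} we use it to show that two diagonalizable elements, central in $A$ and in $B$ respectively, generate a metabelian algebra (Proposition \ref{prop:two}). In Section \ref{sec:grading} we turn a minimal counterexample into an algebra with two finite gradings, one attached to each summand (Proposition \ref{prop:hull}). To do so we adjoin the missing eigenvalues as scalars, in the spirit of the trace rings of PI theory \cite{Ra}, and then localize as in the theory of rings of quotients \cite{St}. The localized algebra need not be a sum of two nilpotent subalgebras. In Section \ref{sec:main} we recover such a sum from the tangential derivations, in the sense of \cite{AT}, of the algebra generated by the two grading operators, and we finish the proof. Section \ref{sec:post} contains the applications to post-Lie algebras (Theorem \ref{thm:post}) and to groups.

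The proof gives no explicit value for $f(c,d)$. Nor does it decide whether the derived length of a product of two finite nilpotent groups of odd order is bounded in terms of their classes; compare \cite[Problem 14.43]{Kou}. Corollary \ref{cor:lazard} covers only a special class of such groups.

\subsection{Conventions}

Lie algebras may have infinite dimension. From Section \ref{sec:fact} to Subsection \ref{ssec:zero}, the ground field $\K$ is uncountable and algebraically closed. Unadorned tensor products and $\Hom$ are over $\K$, and $\U(L)$ is the enveloping algebra over $\K$. We write $\gamma_1L=L$, $\gamma_{n+1}L=[\gamma_nL,L]$ for the lower central series and $L^{(r)}$ for the derived series. The ideal $L^{(r)}$ is additively generated by the values of a multilinear commutator $\Delta_r$ in $2^r$ variables. A \emph{diagonalizable} operator is always required to have finitely many eigenvalues.

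If $X$ is a set of operators on $M$, then $X^nM$ is the span of the elements $x_1\cdots x_nm$ with $x_\nu\in X$ and $m\in M$. We say that $X$ \emph{acts nilpotently}, with index at most $n$, if $X^nM=0$. The modules on which a Lie algebra acts nilpotently are closed under submodules, quotients, extensions, $\otimes$ and $\Hom$. The index of a tensor product is at most the sum of the indices.

\section{Factorizations}\label{sec:fact}

This section contains two lemmas, valid in every characteristic. The first describes the modules generated by invariants of one summand. The second applies this description to the ideal generated by the last term of its lower central series.

\begin{defn}
A \emph{factorization} is a triple $(L,A,B)$, where $A$ and $B$ are nilpotent subalgebras of a Lie algebra $L$ and $L=A+B$. The sum need not be direct.
\end{defn}

Quotients of $L$ inherit a factorization. So does every subalgebra $P\supseteq B$, because $P=(A\cap P)+B$. Every statement about $A$ and $B$ may also be used with their roles exchanged.

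\begin{lem}\label{lem:inv}
Let $M$ be an $L$-module and $W$ a subspace with $AW=0$. For every $u\in\U(L)$ there is $v\in\U(B)$ such that $uw=vw$ for all $w\in W$. If $W$ generates $M$, then $LM=BM$.
\end{lem}
\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $\U(L)=\U(B)+\U(L)A$. This gives $v$, with the same augmentation as $u$. Hence $L\,\U(L)W\subseteq B\,\U(B)W$.
\end{proof}

Suppose that $\gamma_{c+1}A=\gamma_{d+1}B=0$, with $c,d\geq1$. Let $\pi$ be the projection of $L$ along $A$ onto a complement of $A$ contained in $B$. Consider the left-normed commutator
\begin{equation}\label{eq:omega}
\omega(x_1,\dots,x_c)=[x_1-\pi x_1,\dots,x_c-\pi x_c].
\end{equation}
Its values span $\gamma_cA$, which is central in $A$. For a $B$-module $M$, an element $b\in B$ and a set $S\subseteq\{1,\dots,c\}$, define an operator $b_S$ on $\Hom(L^{\otimes c},M)$ by
\[
(b_S\psi)(x_1,\dots,x_c)=b\,\psi(x_1,\dots,x_c)-\sum_{\nu\in S}\psi(x_1,\dots,[b,x_\nu],\dots,x_c).
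\]

\begin{lem}\label{lem:identity}
Let $H$ be an ideal of $B$ and $\varepsilon\colon L\to M$ a morphism of $B$-modules. Suppose that $[H,B]^sM=0$. There is a sequence $S_1,\dots,S_n$ of subsets of $\{1,\dots,c\}$, depending only on $c,d,s$, such that
\begin{equation}\label{eq:identity}
(h_n)_{S_n}\cdots(h_1)_{S_1}(\varepsilon\circ u\circ\omega)=0
\end{equation}
for all $h_1,\dots,h_n\in H$ and all $u\in\U(L)$.
\end{lem}
\begin{proof}
For each $S$, the operators $h_S$ define an action of $H$. Let $E_S(m)$ be the space of maps killed by every product of $m$ of them. These actions are restrictions of the natural action of the product of $c+1$ copies of $B$, which has class at most $d$. The estimate for tensor products therefore gives
\begin{equation}\label{eq:shift}
h_TE_S(m)\subseteq E_S(m+d)\qquad\text{for all } h\in H\text{ and all }S,T.
\end{equation}

By Lemma \ref{lem:inv} we may assume that $u\in\U(B)$. Expand $\omega=\sum_S\pm\omega_S$, where the commutator $\omega_S$ has the entry $x_\nu$ for $\nu\in S$ and the entry $\pi x_\nu$ for $\nu\notin S$. By the Leibniz rule, $h_S$ acts on $\omega_S$ by applying $\ad h$ to the entries $\pi x_\nu$, one at a time. These entries lie in $B$, so $\varepsilon\circ\omega_S\in E_S(cd)$.

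Next, $H$ acts by commutators on the image of $\U(B)$ in $\End(M)$, with index at most $sd$. Indeed, after $sd$ such commutators, each surviving monomial has at least $s$ factors in the ideal $[H,B]$ of $B$. Since $h_S(u\psi)=[h,u]\psi+u\,h_S\psi$, it follows that
\[
\varepsilon\circ u\circ\omega_S=u\circ\varepsilon\circ\omega_S\in E_S(m_0),\qquad m_0=(c+s)d.
\]
Now enumerate the sets $S$. Any $m_0$ operators attached to the first set kill the first term. By \eqref{eq:shift}, they leave each remaining term in the corresponding $E_S(m_1)$, where $m_1=m_0(d+1)$. Apply $m_1$ operators attached to the second set, and continue.
\end{proof}

\section{Two diagonalizable elements}\label{sec:two}

In this section $\K$ has characteristic $p>2$. We first construct a Fitting decomposition for algebras having a smallest non-zero ideal. We then use it to study the subalgebra generated by two diagonalizable elements.

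\subsection{A Fitting decomposition}

\begin{lem}\label{lem:comm}
Let $X$ be a set of commuting operators with $x^q=0$ for all $x\in X$. Suppose that, for any $x_1,\dots,x_n\in X$, the family of the $2^n$ products $x_I=\prod_{\nu\in I}x_\nu$ is linearly dependent. Then every product of $nq$ elements of $X$ is zero.
\end{lem}
\begin{proof}
Consider monomials in a fixed finite list of elements of $X$. Among the non-zero ones of largest degree, let $\mu$ be the lexicographically greatest. It suffices to show that $\mu$ involves fewer than $n$ variables.

Otherwise, choose $n$ of them and a non-trivial relation $\sum a_Ix_I=0$. Among the sets of least cardinality with $a_I\neq0$, choose $I_0$ with $x_{I_0}$ lexicographically smallest. Multiply the relation by the formal quotient $\mu/x_{I_0}$. Every term with $I\neq I_0$ vanishes by the choice of $\mu$. Thus $a_{I_0}\mu=0$, a contradiction.
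\end{proof}

\begin{lem}\label{lem:fitting}
Let $(L,A,B)$ be a factorization of at most countable dimension, with $A\neq0$. Suppose that $L$ has a non-zero ideal $N$ contained in every non-zero ideal, and that $B+N$ has finite codimension. Then $L=L_0\oplus L_1$ as a $B$-module, where $B$ acts nilpotently on $L_0$. Moreover, $L_0$ and $L_1$ are the kernel and the image of a diagonalizable power of $\ad h$, for some $h\in B$.
\end{lem}
\begin{proof}
Let $c$ be the exact class of $A$, so that $\omega\neq0$. The simple $L$-module $N$ has at most countable dimension, so $\End_L(N)=\K$ by Dixmier's version of Schur's lemma.

\emph{Step 1: scalar relations.} Evaluate \eqref{eq:identity} at a point where $\omega$ is non-zero, and expand. We obtain elements $y_I\in\gamma_cA$, indexed by $I\subseteq\{1,\dots,n\}$ and not all zero, such that
\[
\sum_Ih_I\,\varepsilon(uy_I)=0\qquad\text{for all }u\in\U(L).
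\]
Here $h_I$ is the ordered product of the $h_\nu$ with $\nu\in I$. The submodule of $L^{\oplus2^n}$ generated by $(y_I)$ meets $N^{\oplus2^n}$ non-trivially. Indeed, a coordinate outside $N$ can be sent to a non-zero element of $N$, and we can repeat this until all the coordinates are in $N$. The intersection contains a simple submodule, necessarily of the form $\{(a_Iv)_I:v\in N\}$. Hence there are scalars $a_I$, not all zero, with
\begin{equation}\label{eq:scalar}
\sum_Ia_Ih_I=0\quad\text{on }\varepsilon(N).
\end{equation}

\emph{Step 2: the decomposition.} Let $q\geq d$ be a power of $p$. For $h\in B$, the derivation $\zeta_h=(\ad h)^q$ kills $B$. These derivations therefore commute with $\ad B$ and with each other. Apply Lemma \ref{lem:identity} to
\[
L\rtimes\K\zeta_h=A+(B\oplus\K\zeta_h),
\]
with $H=\K\zeta_h$, $\varepsilon$ the identity and $s=1$. The elements $y_I$ still lie in $L$, so Step 1 applies. It shows that $\zeta_h$ satisfies on $N$ a non-zero polynomial whose degree is bounded independently of $h$. The same holds on $L$, since $\zeta_h(B+N)\subseteq N$ and $B+N$ has finite codimension. After replacing $q$ by a larger power of $p$, all the $\zeta_h$ are diagonalizable, with a bounded number of eigenvalues.

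Let $B'$ be a finite-dimensional subspace of $B$. The $\zeta_h$ with $h\in B'$ span a finite-dimensional space, so they are simultaneously diagonalizable. Their joint eigenvalues are polynomial functions on $B'$. A general point of $B'$ separates these functions, so their number is bounded independently of $B'$. Choose $B'$ for which the number of non-zero functions is largest. Enlarging $B'$ cannot shrink the joint kernel, since that would increase this number. Thus, for general $h\in B'$,
\[
L_0:=\ker\zeta_h=\bigcap_{b\in B}\ker\zeta_b.
\]
Put $L_1=\zeta_h(L)$. Let $\varepsilon\colon L\to L_0$ be the projection and $N_0=\varepsilon(N)=N\cap L_0$.

\emph{Step 3: nilpotency.} We show by descending induction on $m$ that $H=\gamma_mB$ acts nilpotently on $L_0$. This is clear for $m>d$. Suppose that it holds for $H'=\gamma_{m+1}B=[H,B]$. Then Lemma \ref{lem:identity} applies, and \eqref{eq:scalar} holds on $N_0$. The elements of $H$ act on $N_0/H'N_0$ by commuting operators with zero $q$-th power. By Lemma \ref{lem:comm}, this action is nilpotent.

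The factors of the finite filtration $(H')^rN_0$ are quotients of $(H')^{\otimes r}\otimes N_0/H'N_0$. So $H$ acts nilpotently on $N_0$, and hence on $B+N_0$. By Engel's theorem, it also acts nilpotently on the finite-dimensional space $L_0/(B+N_0)$.
\end{proof}

\subsection{The subalgebra generated by two central elements}

\begin{prop}\label{prop:two}
Let $A$ and $B$ be nilpotent subalgebras of a Lie algebra of at most countable dimension. Let $z$ be central in $A$ and $t$ central in $B$, with $\ad z$ and $\ad t$ diagonalizable. Suppose that the subalgebra $F$ generated by $z$ and $t$ is an ideal contained in $A+B$. Then $J=[F,F]$ is abelian, and $[z,J]=[t,J]=J$.
\end{prop}
\begin{proof}
As for the factorizer of a normal subgroup \cite{AFG}, replace $A$ and $B$ simultaneously by $A\cap(B+F)$ and $B\cap(A+F)$. Then
\[
L:=A+B=A+F=B+F
\]
is a subalgebra. We have $[L,z]=[F,z]$ and $[L,t]=[F,t]$, so $[L,F]\subseteq J$.

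Note that $J$ is the ideal of $F$ generated by $[z,t]$. Since $\ad z$ is diagonalizable, $[z,t]\in J\cap[z,F]=[z,J]$. If $J$ is abelian, then $\ad z$ and $\ad t$ commute on $J$. In that case $[z,J]$ is an ideal of $F$, and so equals $J$; likewise $[t,J]=J$. It remains to prove that $J$ is abelian.

Let $W$ be the finite-dimensional span of the elements $(\ad z)^r(\ad t)^s[z,t]$. If $[W,W]=0$, induction on $r$ shows that $W$ is stable under $\ad t$, so that $W=J$. Suppose then that $[W,W]\neq0$. By Zorn's lemma, we may pass to a quotient of $L$ in which $[W,W]$ is non-zero and lies in every non-zero ideal. Let $N$ be the ideal which it generates. The preceding remarks apply to $L/N$. Thus $J=W+N$, and both $\ad z$ and $\ad t$ are bijective on $J/N$. In particular, $A+N$ and $B+N$ have finite codimension.

We claim that, possibly after exchanging $(A,z)$ and $(B,t)$, there are a central ideal $Z\subseteq J$ of $L$ and an element $h\in A$ such that $\ad h$ is bijective on $J/Z$. If $N$ is central, take $Z=N$ and $h=z$. Otherwise $[L,N]=N$. Apply Lemma \ref{lem:fitting} to both summands, obtaining spaces $L_0(A)$ and $L_0(B)$. If $N\cap L_0(B)\neq0$, then $N$ is generated by a $B$-invariant element, and Lemma \ref{lem:inv} gives $[A,N]=N$. The space $N\cap L_0(A)$ is a direct summand of the $A$-module $N$ on which $A$ acts nilpotently, so it is zero. By symmetry, we may therefore assume that $N\cap L_0(A)=0$. Since $\ad z$ is bijective on $J/N$, also $J\cap L_0(A)=0$. The claim follows with $Z=0$.

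Let $q$ be a power of $p$ which is at least the class of $A$. The derivation $\zeta=(\ad h)^q$ of $L/Z$ kills the image of $A$, and its image is $J/Z$. In $(L/Z)\rtimes\K\zeta$ we therefore have
\[
[B,\zeta]=J/Z.
\]
Use superscripts for components in the generalized eigenspaces of $\ad t$. These spaces are stable under $B$, so $(J/Z)^\beta=[B,\zeta^\beta]$ for every $\beta\in\K$. Fix $\alpha\neq0$. Since $\zeta^\alpha\in J/Z$, there is $b\in B$ with $[b,\zeta]=\zeta^\alpha$. Equivalently, $[b,\zeta^\beta]=\delta_{\alpha\beta}\zeta^\beta$ for all $\beta$. Consequently
\[
(\ad b-\delta_{\alpha\beta})[b',\zeta^\beta]=[\,[b,b'],\zeta^\beta]\qquad(b'\in B).
\]
Thus $\ad b-\delta_{\alpha\beta}$ is nilpotent on $(J/Z)^\beta$. It is also nilpotent on $J^\beta$, because $Z$ is central.

If $\beta\neq0$, then $\ad b$ has generalized eigenvalue $1+\delta_{\alpha\beta}\neq0$ on $[J^\alpha,J^\beta]$, while it is nilpotent on $J^{\alpha+\beta}$. Hence $[J^\alpha,J^\beta]=0$, and $V=\bigoplus_{\alpha\neq0}J^\alpha$ is abelian. Since $z-z^0\in V$, the space $V$ is stable under $\ad z$ as well as $\ad t$. It contains $[z,t]$, so $V=J$. This contradicts $[W,W]\neq0$.
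\end{proof}

\section{Grading a minimal counterexample}\label{sec:grading}

In this section the characteristic is arbitrary. We assume that a non-solvable factorization exists, and we construct one which lies in an algebra with two finite gradings.

\subsection{The choice of a type}

Say that a factorization has \emph{type} $(c,d,i,j)$, where the entries are non-negative integers, if $\gamma_{c+1}A=\gamma_{d+1}B=0$ and both $\gamma_{i+1}A$ and $\gamma_{j+1}B$ act nilpotently on $L$. Every factorization has a type. A type is inherited by quotients, by subalgebras containing $A$ or $B$, by extensions of scalars and by ultrapowers.

Fix a type which admits a non-solvable factorization, with $c+d+i+j$ minimal. From now on, a \emph{counterexample} is a non-solvable factorization of this type.

\begin{lem}\label{lem:min}
The integers $c,d,i,j$ are positive. If $(L,A,B)$ has this type, then:
\begin{enumerate}
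\item the quotient of $L$ by the ideal generated by $\gamma_cA$ is solvable;
\item if $\gamma_iA$ or $\gamma_jB$ acts nilpotently on $L$, then $L$ is solvable.
\end{enumerate}
\end{lem}
\begin{proof}
Clearly $c,d\geq1$, and (1) follows from minimality. So does (2), once we know that $i,j\geq1$.

Let $P\supseteq B$ be a subalgebra, and let $I$ be the ideal of $P$ generated by $\gamma_c(A\cap P)$. By (1), $P/I$ is solvable. By Lemma \ref{lem:inv}, $[P,I]=[B,I]$. Hence $P^{(r)}\subseteq[B,P]$ for some $r$, and the subalgebra $B+P^{(r)}$ lies in $B+[B,P]$. Start from $P=L$ and repeat this $n$ times. It follows that $B+(\ad B)^nL$ contains a term of the derived series of $L$, for every $n$. If $j=0$, this makes $L$ solvable. Thus $j\geq1$, and similarly $i\geq1$.
\end{proof}

\subsection{Adjoining the weights}

Let $C$ be a commutative unital $\K$-algebra and $H$ a nilpotent Lie algebra over $\K$. A \emph{weight} is a $\K$-linear map $\lambda\colon H\to C$ which vanishes on $[H,H]$. We write $\kk_\lambda$ for the ideal generated by its values, and $H-\lambda$ for the set of operators $h-\lambda(h)$. A $C$-module with a $C$-linear action of $H$ is \emph{triangular} if it has a finite filtration by $H$-stable $C$-submodules such that $H$ acts on each factor through a weight.

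\begin{defn}
A factorization is \emph{over $C$} if $L$ is a Lie algebra over $C$ and $A,B$ are $C$-submodules. It is \emph{$B$-split} if there are a nilpotent Lie algebra $H_B$ and a homomorphism $H_B\to B$, with image containing $\gamma_jB$, which make $L$ triangular. The term \emph{$A$-split} is defined similarly, using $\gamma_iA$.
\end{defn}

These properties pass to quotients by ideals which are $C$-submodules. They also pass to $L\otimes_CC'$, on replacing $H_B$ by $H_B\otimes C'$ and extending the weights linearly.

\begin{prop}\label{prop:split}
There is a counterexample which is both $A$-split and $B$-split.
\end{prop}
\begin{proof}
Given a counterexample $L$ over $C_0$, we construct a commutative $C_0$-algebra $C$ and a non-solvable $B$-split quotient of $L\otimes_{C_0}C$. Doing this first with $C_0=\K$, and then again with $A$ and $B$ exchanged, proves the proposition.

Put $H=\gamma_jB$. Let $L$ and $C_0$ act on $\Hom(L^{\otimes c},L)$ through the values. Let $R$ be the algebra of operators generated by $C_0$ and by precomposition with $\ad h$ in any one argument, for $h\in H$. It commutes with $L$. Let $\mathfrak n$ be the ideal of $R$ generated by the precompositions with $h\in[H,H]$. Since $[H,H]$ is an ideal of $H$ acting nilpotently on $L$, the ideal $\mathfrak n$ is nilpotent. The algebra $C=R/\mathfrak n$ is commutative. With $\omega$ as in \eqref{eq:omega}, set
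\[
X=R\,\U(L)\,\omega,\qquad Y=X/\mathfrak nX,
\]
and let $L'$ be the image of $L\otimes_{C_0}C$ in $\End_C(Y)$.

Suppose that $L'$ is solvable. Each $\mathfrak n^mX/\mathfrak n^{m+1}X$ is a sum of quotients of the $L$-module $Y$. Hence some $L^{(r)}$ kills $X$, and so centralizes the ideal generated by $\gamma_cA$. By Lemma \ref{lem:min}, this ideal contains a term of the derived series of $L$. Then $L$ is solvable, a contradiction.

For $S\subseteq\{1,\dots,c\}$, let $\lambda_S(h)\in C$ be the class of the sum of the precompositions with $\ad h$ in the arguments belonging to $S$. This defines a weight. Lemma \ref{lem:identity}, with $M=L$ and $\varepsilon$ the identity, gives
\[
(H-\lambda_{S_n})\cdots(H-\lambda_{S_1})Y=0.
\]
Thus $Y$ is triangular, for the filtration $Y_0=Y$, $Y_m=(H-\lambda_{S_m})Y_{m-1}$. Filter $\End_C(Y)$ by the submodules
\[
\{\varphi:\ \varphi(Y_a)=0,\ \varphi(Y_{a-1})\subseteq Y_b\},\qquad 1\leq a\leq n,\quad 0\leq b\leq n.
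\]
The successive factors embed in modules $\Hom_C(Y_{a-1}/Y_a,Y_{b-1}/Y_b)$, on which $H$ acts through $\lambda_{S_b}-\lambda_{S_a}$. So $\End_C(Y)$ and its submodule $L'$ are triangular. We may take $H_B=H\otimes C$.
\end{proof}

\subsection{Localization}

For a counterexample as in Proposition \ref{prop:split}, let $\Gamma_A$ and $\Gamma_B$ be the spans, over the prime field, of the weights in the two filtrations. Let $\FF$ be the set of finite products of the ideals $\kk_\lambda$, where $\lambda$ is a non-zero element of $\Gamma_A$ or $\Gamma_B$. This set is countable. An element of a $C$-module is \emph{torsion} if it is killed by an ideal in $\FF$.

\begin{lem}\label{lem:tf}
The counterexample in Proposition \ref{prop:split} can be chosen torsion-free.
\end{lem}
\begin{proof}
Choose it with $\dim\Gamma_A+\dim\Gamma_B$ minimal. Replace all the data, including $C$, $H_A$ and $H_B$, by their ultrapowers with respect to a non-principal ultrafilter on $\mathbb N$. The two dimensions do not change. The new data are countably saturated \cite[Theorem 6.1.1]{CK}: countably many first-order conditions on finitely many unknowns have a common solution whenever every finite subfamily has one. For $\kk\in\FF$, the condition $\kk x\neq0$ is first-order. Indeed, it says that $\lambda_1(h_1)\cdots\lambda_m(h_m)x\neq0$ for some $h_1,\dots,h_m$, where the weights $\lambda_\nu$ are fixed.

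For $\lambda\neq0$, passing to $L/\kk_\lambda L$ over $C/\kk_\lambda$ lowers the sum of the dimensions. This quotient is therefore solvable. Since $[\kk L,\kk'L]\subseteq\kk\kk'L$, the quotient $L/\kk L$ is solvable for every $\kk\in\FF$. Hence $\kk L$ is not solvable, and $\kk L^{(r)}\neq0$ for every $r$. As $\FF$ is closed under products, saturation gives, for each $r$, a value of $\Delta_r$ which is not torsion. Thus $L/T$ is not solvable, where $T$ is the ideal of torsion elements.

It remains to check that $L/T$ is torsion-free. Let $x\notin T$ and $\kk=\kk_{\lambda_1}\cdots\kk_{\lambda_m}$. For every $\kk'\in\FF$ there are $h_1,\dots,h_m$ with $\kk'\lambda_1(h_1)\cdots\lambda_m(h_m)x\neq0$. By saturation, one choice works for all $\kk'$. Hence $\kk x\not\subseteq T$.
\end{proof}

\begin{lem}\label{lem:weights}
Let $M$ be a torsion-free triangular module for $H=H_B$, with weights in $\Gamma_B$. For $\lambda\in\Gamma_B$, let $M^\lambda$ consist of the elements killed by some power of $H-\lambda$. Then the sum of the $M^\lambda$ is direct, only finitely many are non-zero, and $H-\lambda$ acts nilpotently on $M^\lambda$. Moreover, $\kk M\subseteq\bigoplus_\lambda M^\lambda$ for some $\kk\in\FF$.
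\end{lem}
\begin{proof}
Suppose that $M^\lambda$ meets $M^{\mu_1}+\dots+M^{\mu_m}$ non-trivially, with all $\mu_\nu\neq\lambda$ and $m$ minimal. The intersection contains an element $x\neq0$ killed by $H-\lambda$. Applying a high power of $H-\mu_1$ and using minimality, we get $\kk_{\lambda-\mu_1}^nx=0$. This is impossible, so the sum is direct.

Now let $M$ be any triangular module with weights in $\Gamma_B$, possibly with torsion. We construct finitely many submodules $M_\lambda$, with $H-\lambda$ nilpotent on $M_\lambda$, such that $\kk M\subseteq\sum M_\lambda$ for some $\kk\in\FF$. Let $M'$ be the last non-zero term of the filtration and $\mu$ its weight. By induction on the length, we have such submodules in $M/M'$. Let $P_\lambda$ be their preimages, and put $M_\mu=P_\mu$. For $\lambda\neq\mu$, let $M_\lambda$ be the image of the $H$-equivariant map
\[
H\otimes(P_\lambda/M')\longrightarrow M,\qquad h\otimes x\longmapsto(h-\mu(h))x.
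\]
Since $H$ is nilpotent, $H-\lambda$ acts nilpotently on $M_\lambda$. On $P_\lambda/(M_\lambda+M')$, the set $H-\mu$ acts as zero and $H-\lambda$ acts nilpotently. A power of $\kk_{\lambda-\mu}$ therefore kills this quotient, which completes the construction.

If $M$ is torsion-free, directness gives $\kk M^\lambda\subseteq M_\lambda$. The remaining assertions follow.
\end{proof}

\begin{prop}\label{prop:hull}
There are a counterexample $L$, split as above, and a torsion-free Lie algebra $\hL\supseteq L$ over $C$ with the following properties.
\begin{enumerate}
\item Every $x\in\hL$ satisfies $\kk x\subseteq L$ for some $\kk\in\FF$.
\item There is a grading $\hL=\bigoplus_{\lambda\in\Gamma_B}\hL^\lambda$ by $C$-submodules, with finitely many non-zero components, such that $H_B-\lambda$ acts nilpotently on $\hL^\lambda$. For some $\kk\in\FF$ we have $\kk L\subseteq\sum_\lambda(L\cap\hL^\lambda)$.
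\item The component $\hL^0$ is solvable and contains $B$.
\end{enumerate}
There is also a grading by $\Gamma_A$ with the corresponding properties.
\end{prop}
\begin{proof}
Take $L$ as in Lemma \ref{lem:tf}, and put
\[
\hL=\varinjlim_{\kk\in\FF}\Hom_C(\kk,L).
\]
Multiplication embeds $L$ in $\hL$. If $x$ is represented by $\varphi\colon\kk\to L$, then $\kappa x=\varphi(\kappa)$ for $\kappa\in\kk$. This proves (1) and shows that $\hL$ is torsion-free. If $\kk x$ and $\kk'y$ lie in $L$, define $[x,y]$ on $\kk\kk'$ by
\[
\sum\kappa_\nu\kappa'_\nu\longmapsto\sum[\kappa_\nu x,\kappa'_\nu y].
\]
Multiplying the right side by $\kappa\kappa'$, with $\kappa\in\kk$ and $\kappa'\in\kk'$, gives $(\sum\kappa_\nu\kappa'_\nu)[\kappa x,\kappa'y]$. So the map is well defined. The Lie identities follow from torsion-freeness in the same way.

Apply Lemma \ref{lem:weights} to $L$. Let $\hL^\lambda$ consist of the elements $x$ with $\kk x\subseteq L^\lambda$ for some $\kk\in\FF$. Every $x\in\hL$ satisfies $\kk x\subseteq\bigoplus L^\lambda$ for a suitable $\kk$, and the maps $\kappa\mapsto(\kappa x)^\lambda$ define its components. Since $[L^\lambda,L^\mu]\subseteq L^{\lambda+\mu}$, this proves (2).

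Finally, $B\subseteq L^0$ because $B$ is nilpotent, and $\gamma_jB$ acts nilpotently on $L^0$. By Lemma \ref{lem:min}, $L^0$ is solvable. By torsion-freeness, $\hL^0$ satisfies the same identity $\Delta_r=0$.
\end{proof}

\section{The solvability theorem}\label{sec:main}

We now show that the algebras of Proposition \ref{prop:hull} cannot exist outside characteristic $2$. We then pass from fields to Lie rings.

Let $\D=\Der_C(\hL)$. Call an ideal of $C$ \emph{dense} if it kills no non-zero element of $\hL$. It then kills no non-zero element of $\D$. The ideals in $\FF$ are dense, and a product of dense ideals is dense. For a $C$-submodule $Y$ of $\hL$ or of $\D$, let $\cl Y$ consist of the elements $x$ for which $\{\kappa\in C:\kappa x\in Y\}$ is dense. Directly from the definition,
\[
\cl0=0,\qquad\cl L=\hL,\qquad\cl\cl Y=\cl Y,\qquad[\cl Y,\cl Y']\subseteq\cl[Y,Y'].
\]
In particular, $\cl$ takes ideals to ideals and solvable subalgebras to solvable subalgebras.

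\subsection{Odd characteristic}

Suppose that $\K$ has characteristic $p>2$. Choose an additive embedding $\chi\colon\Gamma_B\to\K$, and let $t\in\D$ act on $\hL^\lambda$ by the scalar $\chi(\lambda)$. Define $z\in\D$ in the same way from the grading by $\Gamma_A$. These derivations are diagonalizable and have solvable kernels. Moreover, $z(A)=0$ and $t(B)=0$.

The grading by $\Gamma_B$ induces a finite grading $\D=\bigoplus\D^\alpha$. Its components are the eigenspaces of $\ad t$, and $H_B-\alpha$ acts nilpotently on $\D^\alpha$. We write $z=\sum z^\alpha$ accordingly. Consider the ideal
\[
\Q=\cl(\ad L)=\cl(\ad\hL)
\]
of $\D$. Since $H_B$ acts trivially on $\D/\ad\hL$, a power of $\kk_\alpha$ sends $\D^\alpha$ into $\ad\hL$. Therefore
\begin{equation}\label{eq:quasi}
\D^\alpha\subseteq\Q\qquad\text{for }\alpha\neq0.
\end{equation}

\begin{lem}\label{lem:separate}
For each non-zero $\alpha\in\Gamma_B$ there are a dense ideal $\mathfrak a$ and elements $b_\kappa\in B$, for $\kappa\in\mathfrak a$, such that
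\[
[\ad b_\kappa,z^\beta]=\delta_{\alpha\beta}\,\kappa z^\beta\qquad\text{for all }\beta\neq0.
\]
\end{lem}
\begin{proof}
Let $F$ be the subalgebra of $\D$ generated \emph{over $\K$} by $z$ and $t$, and let $J=[F,F]$. By \eqref{eq:quasi}, $J\subseteq\Q$. Let $\mathcal A$ consist of the derivations $D\in\Der_\K(F)$ for which the ideal
\[
\{\kappa\in C:\ \text{there is }a\in A\text{ with }\kappa D(w)=[\ad a,w]\text{ for all }w\in F\}
\]
is dense. If $\kappa D$ and $\kappa'D'$ are induced by $a$ and $a'$, then $\kappa\kappa'[D,D']$ is induced by $[a,a']$. It follows that $\mathcal A$ is a nilpotent Lie algebra over $\K$. Its elements kill $z$. Define $\mathcal B$ in the same way from $B$. It is nilpotent and its elements kill $t$.

Let $u\in J$. For $\kappa$ in a dense ideal, we can write
\begin{equation}\label{eq:decomp}
\kappa u=\ad a_\kappa+\ad b_\kappa,\qquad a_\kappa\in A,\quad b_\kappa\in B.
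\end{equation}
Then $[\ad a_\kappa,z]=0$ and $[\ad a_\kappa,t]=\kappa[u,t]$. For a Lie polynomial $w$ in two variables, let $w'\in F$ be the result of applying the Leibniz rule with $z\mapsto0$ and $t\mapsto[u,t]$. We have
\[
[\ad a_\kappa,w(z,t)]=\kappa w'.
\]
By density, $w(z,t)=0$ implies $w'=0$. So $w(z,t)\mapsto w'$ is a well-defined derivation $D\in\mathcal A$. By \eqref{eq:decomp}, $\ad_Fu-D\in\mathcal B$.

The ideal $\ad_FF$ of $\Der_\K(F)$ is thus contained in the sum of the nilpotent subalgebras $\mathcal A+\K\ad_Fz$ and $\mathcal B+\K\ad_Ft$. The elements $\ad_Fz$ and $\ad_Ft$ are central in the respective subalgebras, and they act diagonalizably on $\Der_\K(F)$. This last algebra has at most countable dimension, because $F$ has two generators. Proposition \ref{prop:two} now shows that $J=[z,J]$ modulo the center of $F$.

Since $z^\alpha\in J$, we may choose $u\in J$ such that $[u,z]-z^\alpha$ is central in $F$, and hence lies in $\D^0$. For this $u$, equation \eqref{eq:decomp} gives $[\ad b_\kappa,z]=\kappa[u,z]$. Take the components of non-zero degree.
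\end{proof}

\begin{prop}\label{prop:odd}
There is no counterexample in odd characteristic.
\end{prop}
\begin{proof}
Let $x\in L$ act on $\D$ by commutation with $\ad x$. Since $A$ kills $z$, Lemma \ref{lem:inv} gives
\[
I:=C\,\U(L)z=C\,\U(B)z.
\]
We have $[\Q,\cl I]\subseteq\cl I$. The projection of $I$ to $\D^\beta$ is $I_\beta=C\,\U(B)z^\beta$. Lemma \ref{lem:weights}, applied to $I$, shows that $I_\beta\subseteq\cl I$. Hence
\begin{equation}\label{eq:graded}
\cl I=\bigoplus_\beta\cl I_\beta.
\end{equation}

Fix $\alpha\neq0$, and let $\theta_\kappa$ be the action on $\D$ of the element $b_\kappa$ of Lemma \ref{lem:separate}. For $s\in\K$, let $\D(s)$ consist of the elements killed by all sufficiently long products of the operators $\theta_\kappa-s\kappa$, with $\kappa\in\mathfrak a$. These are $C$-submodules, stable under the $\theta_\kappa$, and $[\D(s),\D(s')]\subseteq\D(s+s')$.

If $s\neq s'$, then $\D(s)\cap\D(s')=0$. Otherwise the intersection would contain a non-zero element killed by every $\theta_\kappa-s\kappa$, and a power of $\mathfrak a$ would kill that element. By density, we even have
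\begin{equation}\label{eq:disjoint}
\D(s)\cap\cl\D(s')=0\qquad(s\neq s').
\end{equation}
For $\beta\neq0$ and $v\in\U(B)$,
\[
(\theta_\kappa-\delta_{\alpha\beta}\kappa)(vz^\beta)=[b_\kappa,v]z^\beta.
\]
The adjoint action of $B$ is nilpotent on each term of the standard filtration of $\U(B)$. Thus $I_\beta\subseteq\D(\delta_{\alpha\beta})$.

Let $\beta$ and $\gamma$ be non-zero. If $\alpha+\beta\neq0$, then \eqref{eq:quasi} and \eqref{eq:graded} give
\[
[I_\alpha,I_\beta]\subseteq\D(1+\delta_{\alpha\beta})\cap\cl I_{\alpha+\beta}\subseteq\D(1+\delta_{\alpha\beta})\cap\cl\D(0).
\]
This is zero by \eqref{eq:disjoint}, since $p\neq2$. For the same reason $-\alpha\neq\alpha$, and so
\[
[\,[I_\alpha,I_{-\alpha}],I_\gamma]\subseteq\D(1+\delta_{\alpha\gamma})\cap\cl\D(\delta_{\alpha\gamma})=0.
\]
As $\alpha$ was arbitrary, the space $V=\bigoplus_{\beta\neq0}\cl I_\beta$ satisfies $[\,[V,V],V]=0$.

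Let $\mathcal P=\Q\cap\cl I$. This is an ideal of $\Q$, and $\mathcal P=\mathcal P^0\oplus V$. The component $\mathcal P^0$ lies in $\cl(\ad\hL^0)$, so it is solvable. Since $V+[V,V]$ is a nilpotent ideal of $\mathcal P$, the algebra $\mathcal P$ is solvable. Therefore $\{x\in\hL:\ad x\in\mathcal P\}$ is a solvable ideal of $\hL$. It contains $z(\hL)$, because $\ad(zx)=[z,\ad x]$. But $\hL=z(\hL)\oplus\ker z$, and $\ker z$ is solvable. So $\hL$ is solvable, a contradiction.
\end{proof}

\subsection{Characteristic zero}\label{ssec:zero}

We need this case to obtain a bound which does not depend on the prime. Here the weights can be ordered, and one of the two gradings suffices.

\begin{prop}\label{prop:zero}
There is no counterexample in characteristic zero.
\end{prop}
\begin{proof}
Order the group $\Gamma_B$, and write $\hL=\hL^-\oplus\hL^0\oplus\hL^+$. The subalgebras $P^\pm=\hL^0\oplus\hL^\pm$ are solvable and contain $B$. Put $A_\pm=A\cap P^\pm$, so that $L\cap P^\pm=A_\pm+B$. By Proposition \ref{prop:hull}(2), and since $A\cap B\subseteq A_+$, there is $\kk\in\FF$ with
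\begin{equation}\label{eq:pm}
\kk A\subseteq A_++A_-.
\end{equation}

We have $(\ad A_+)^cL\subseteq P^+$, so $A_+$ acts nilpotently on $\hL/P^+$ by torsion-freeness. Define $P^+$-submodules by
\[
P_0=P^+,\qquad P_{m+1}=\{x\in P_m:[x,\hL]\subseteq P_m\}.
\]
The module $P_m/P_{m+1}$ embeds in $\Hom(\hL/P^+,\hL/P_m)$. By induction, $A_+$ acts nilpotently on every $\hL/P_m$. Choose $m$ with $(\ad\hL^-)^m\hL=0$. The ideal generated by $P_m$ is $\U(\hL^-)P_m$. It lies in $P^+$, so it is solvable. Do the same for $A_-$, and let $R$ be the closure of the sum of the two ideals. Then $R$ is solvable, $\hL/R$ is torsion-free, and both $A_+$ and $A_-$ act nilpotently on it.

We claim that $A$ acts nilpotently on every torsion-free module $M$ with $A_+^aM=A_-^bM=0$. Use induction on $a+b$, the cases $a=0$ and $b=0$ being trivial. Put
\[
M_1=\{x\in M:A_-^{b-1}\U(A)x=0\},\qquad M_2=\{x\in M:Ax\subseteq M_1\}.
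\]
Let $w\in A_+^{a-1}M$, so that $A_+w=0$. Then $\kk^nA^nw\subseteq A_-M$ for $n\geq1$. To see this by induction on $n$, split the first factor using \eqref{eq:pm} and move its $A_+$-part to the right. Hence $w\in M_2$. The induction hypothesis now applies to the torsion-free modules $M_1$ and $M/M_2$, and $A$ kills $M_2/M_1$. This proves the claim.

Thus $A$ acts nilpotently on $L/(L\cap R)$. This quotient is solvable by Lemma \ref{lem:min}, and so is $L$.
\end{proof}

\subsection{Fields and Lie rings}

\begin{thm}\label{thm:field}
Over any field of characteristic different from $2$, a Lie algebra which is the sum of two nilpotent subalgebras is solvable.
\end{thm}
\begin{proof}
Extend scalars to an uncountable algebraically closed field, and apply Propositions \ref{prop:odd} and \ref{prop:zero}.
\end{proof}

\begin{thm}\label{thm:ring}
For all $c,d$ there is an integer $f(c,d)$ with the following property. If a Lie ring $L$ is the sum of two nilpotent subrings of classes at most $c$ and $d$, then $2L$ is solvable of derived length at most $f(c,d)$. In particular, the same bound holds for $L$ when multiplication by $2$ is surjective or injective.
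\end{thm}
\begin{proof}
The class $\mathcal C$ of these Lie rings is closed under Cartesian products. Applying Theorem \ref{thm:field} to such products, we find an integer $r$ such that $\Delta_r$ vanishes on every $\mathbb Q$-algebra in $\mathcal C$.

There is an integer $N\geq1$ with $NL^{(r)}=0$ for all $L\in\mathcal C$. Otherwise, for each $n$ we could choose $L_n\in\mathcal C$ and a value of $\Delta_r$ in $L_n$ which is not killed by $n!$. These would give a non-zero value of $\Delta_r$ in $(\prod L_n)\otimes_{\mathbb Z}\mathbb Q$.

Write $N=2^em$ with $m$ odd, and let $L\in\mathcal C$. By Theorem \ref{thm:field}, $L/pL$ is solvable for each prime $p$ dividing $m$. Since $[aL,bL]\subseteq abL$ for integers $a$ and $b$, the ring $L/mL$ is solvable. For large $s$ we therefore have $(2L)^{(s)}=2^{2^s}L^{(s)}\subseteq NL$, and $(2L)^{(s+r)}=0$.

So $2L$ is solvable for every $L\in\mathcal C$. Taking products once more shows that its derived length is bounded. The last assertion follows from $(2L)^{(s)}=2^{2^s}L^{(s)}$.
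\end{proof}

\section{Post-Lie algebras and their groups}\label{sec:post}

We return to the comparison of the two brackets of a post-Lie algebra. The passage to a factorization is the one used in finite dimension in \cite{BDV}.

\begin{thm}\label{thm:post}
Let $\g$ be a post-Lie algebra over a commutative ring, and suppose that $\overline\g$ is nilpotent of class at most $c$. Then $(2\g,[-,-])$ is solvable of derived length at most $f(c,c)$. If $2$ is invertible in the ground ring, the same holds for $(\g,[-,-])$.
\end{thm}
\begin{proof}
By \eqref{eq:postlie}, $\overline\g$ acts on $\g$ by derivations. The bracket of $\g\rtimes\overline\g$ is
\[
[(x,u),(y,v)]=\big([x,y]+u\triangleright y-v\triangleright x,\ [[u,v]]\big).
\]
The subrings $\{(0,x):x\in\g\}$ and $\{(x,x):x\in\g\}$ are both isomorphic to $\overline\g$, and their sum is the whole ring. Apply Theorem \ref{thm:ring}.
\end{proof}

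Petravchuk's example \cite{Pe} shows that the factor $2$ cannot be omitted from Theorems \ref{thm:ring} and \ref{thm:post}.

\begin{example}
In characteristic $2$, let $S$ have a basis $x,y,h$ with $[x,y]=h$, $[h,x]=x$ and $[h,y]=y$. Identify $S$ with $\ad S$, and let $L\subseteq\Der S$ be spanned by $S$ and the derivations $X=(\ad x)^2$ and $Y=(\ad y)^2$. The additional non-zero brackets are $[X,y]=x$, $[Y,x]=y$ and $[X,Y]=h$. Then $L=A\oplus B$, where
\[
A=\langle x+h+X,\ y+h+Y\rangle,\qquad B=\langle h,X,Y\rangle.
\]
Here $A$ is abelian and $B$ has class $2$. However, $L$ is not solvable, because $S$ is perfect. If $\pi$ is the projection onto $B$ along $A$, then $u\triangleright v=-[\pi u,v]$ is a post-Lie product on $L$. Its sub-adjacent algebra is isomorphic to $A\times B$.
\end{example}

Next, let $\g$ be a \emph{complete} post-Lie algebra of characteristic zero. By this we mean that $\g=\varprojlim\g/\g_n$ for a filtration $\g=\g_1\supseteq\g_2\supseteq\cdots$ with $[\g_m,\g_n]+\g_m\triangleright\g_n\subseteq\g_{m+n}$. It is shown in \cite[Section 5]{MQS} that the post-Lie Magnus expansion identifies the \emph{composition product}
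\[
x\,\sharp\,y=\operatorname{BCH}_{[-,-]}\big(x,\exp(x)\triangleright y\big)
\]
with the Baker--Campbell--Hausdorff product of $\overline\g$. In this formula $\triangleright$ is extended to the completed enveloping algebra.

\begin{cor}
If the group $(\g,\sharp)$ is nilpotent of class at most $c$, then the Baker--Campbell--Hausdorff group of $(\g,[-,-])$ is solvable of derived length at most $f(c,c)$.
\end{cor}
\begin{proof}
On each $\g/\g_n$, the Malcev correspondence preserves nilpotency class and derived length; see \cite[Chapter 10]{Kh}. Apply Theorem \ref{thm:post} and pass to the inverse limit.
\end{proof}

Finally, let $G$ be a finite $p$-group in which every subgroup generated by three elements has class less than $p$. The class of $G$ itself is unrestricted. The Lazard correspondence \cite{La}, see also \cite[Chapter 10]{Kh}, makes the set $G$ into a Lie ring, compatibly with quotients. Subgroups correspond to subrings, nilpotency class and derived length are preserved, and $ab=a+b$ whenever $a$ and $b$ commute.

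\begin{cor}\label{cor:lazard}
If such a group $G$ is the product of two subgroups $A$ and $B$ of classes at most $c$ and $d$, then its derived length is at most $f(c,d)$.
\end{cor}
\begin{proof}
For $p=2$ the group is abelian, so let $p$ be odd. If a product $ab$, with $a\in A$ and $b\in B$, is central in $G$, then $a$ and $b$ commute. Hence the center of $G$ lies in $A+B$. Induction on the class of $G$ gives $G=A+B$, and Theorem \ref{thm:ring} applies.
\end{proof}

\end{document}
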